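# Beyond the Burgess bound for $\mathrm{GL}(2)\times\mathrm{GL}(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a fixed unitary cuspidal or Eisenstein representation of $\mathrm{GL}(2)$ over a number field. We prove $L(1/2,\pi\times\chi)\ll C(\chi)^{3/8-1/1960+\varepsilon}$ for every unitary Hecke character $\chi$. This breaks the Burgess exponent $3/8$. For prime conductor the saving is $1/464$. We obtain the Weyl exponent $1/3$ in the archimedean aspect, in the depth aspect and for smooth conductors.

## 1. Introduction

Let $F$ be a number field of degree $D$, with integers $\mathcal O$ and adeles $\mathbb A$. Let $\chi$ be a unitary Hecke character of finite conductor $\mathfrak q=\prod\mathfrak p_v^{f_v}$. For finite $v$ put $q_v=\mathrm N\mathfrak p_v$ and $C_v=q_v^{f_v}$. For $v\mid\infty$ write $\chi_v(e^z)=\exp(i\operatorname{Re}\tau_vz)$ with $\tau_v\in F_v$, and put $C_v=(1+|\tau_v|)^{[F_v:\mathbb R]}$. The analytic conductor is $C=C(\chi)=\prod_vC_v$.

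### Previous results

For fixed $\pi$ and general $\chi$, the best known estimate is the Burgess bound
$$L(1/2,\pi\times\chi)\ll C^{3/8+\varepsilon}$$
of Yang [Ya]. It improves Wu [Wu] and extends the work of Bykovskiĭ [By] and Blomer–Harcos [BH] over $\mathbb Q$. Smaller exponents are known in special situations.

* Cubic moments give the Weyl exponent for certain self-dual twists [CI, PY, Ne]. They also give it for all Dirichlet $L$-functions [PY] and for classes of Hecke $L$-functions of cube-free conductor [Ne, BFW]. Söhne [So] treats Hecke $L$-functions of factorable conductor.
* For cusp forms over $\mathbb Q$, the Weyl exponent is known in the $t$-aspect [Go], for high prime powers [BM, GLuQ], and for certain composite moduli [LM].
* Gao, Li and Qi [GLiQ] recently proved the Weyl bound over imaginary quadratic fields of class number one, for $\pi$ and $\chi$ unramified at all finite places.

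To my knowledge, for cuspidal $\pi$ no exponent below $3/8$ was known even for $F=\mathbb Q$ and general characters of prime conductor.

### New results

**Theorem 1.** *Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A)$, or an isobaric sum of two unitary Hecke characters. For every unitary Hecke character $\chi$,*
$$L(1/2,\pi\times\chi)\ll_{F,\pi,\varepsilon}C^{\frac38-\frac1{1960}+\varepsilon}.$$
*In particular $L(1/2,\chi)\ll_{F,\varepsilon}C^{\frac3{16}-\frac1{3920}+\varepsilon}$.*

This follows from two complementary estimates, in which $\pi$ is cuspidal or $\pi=1\boxplus1$. Call $r=\prod_vr_v$ *admissible* if $1\le r_v\le C_v$ for all $v$, and $r_v$ is a power of $q_v$ for finite $v$.

**Theorem 2.** *For every admissible $r$,*
$$L(1/2,\pi\times\chi)\ll_{F,\pi,\varepsilon}C^\varepsilon\big(C^{3/8}r^{-1/8}+(Cr)^{1/4}\big).$$

This is the Weyl bound $C^{1/3+\varepsilon}$ whenever some admissible $r$ is $C^{1/3+o(1)}$. That happens if $\prod_{v\mid\infty}C_v\ge \mathrm N\mathfrak q^{1/2}$, or if all primes dividing $\mathfrak q$ have norm $C^{o(1)}$.

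**Theorem 3.** *Let $\mathfrak m$ be the part of $\mathfrak q$ supported on primes of norm $>C^{1/3}$, and let $C_0=C/\mathrm N\mathfrak m$. Then*
$$L(1/2,\pi\times\chi)\ll_{F,\pi,\varepsilon}C^{\frac38-\frac1{464}+\varepsilon}\,C_0^{\frac{187}{464}}.$$

*Deduction of Theorem 1.* We have $L(s,(\eta_1\boxplus\eta_2)\times\chi)=L(s,\eta_1\chi)L(s,\eta_2\chi)$ and $C(\eta_i\chi)\asymp C$. So it suffices to treat cuspidal $\pi$ and $\pi=1\boxplus1$.

If $C_0\le C^{1/245}$, use Theorem 3 and $\frac1{464}(1-\frac{187}{245})=\frac1{1960}$. Otherwise write $C_0$ as a product of prime norms $\le C^{1/3}$ and archimedean factors close to $1$. Take one factor $\ge C^{1/245}$ if there is one. If not, multiply factors until the product first exceeds $C^{1/245}$. This gives an admissible $r\in[C^{1/245},C^{1/3}]$, and Theorem 2 applies. ∎

### The method

We use amplification [DFI] and a truncated torus period [MV, Wu]. As in [By, BH, FKM, Ya], we regard $\pi$ as having large level, here $C/r$. At infinity we use the analogue of $\Gamma_0$ from [JN]. Estimating the geometric side term by term proves Theorem 2.

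The new point is that for $r=1$ the off-diagonal part is a trilinear form
$$\sum_{m,n}\alpha_1(m)\alpha_2(n)\alpha_3(m-n)H(m,n).$$
Here $m=ad$ and $n=bc$ come from a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and $H$ is a hypergeometric character sum. At the Burgess barrier, $m$ and $n$ have the size of the square root of the modulus, so completion gives nothing.

However, $H$ is homogeneous of degree $0$. We can therefore apply the "$+ab$ shift" (see [FI, KMS]) to both variables with the same $a$, and this preserves the shape of all three weights. The resulting complete sums are stratified by the moment method of Xu [Xu], as developed in [FKMS].

## 2. Notation and counting

We assume that $\varepsilon$ is small and $C$ is large. Implied constants may depend on $F,\pi,\varepsilon$. We write $A\preccurlyeq B$ for $|A|\ll C^{O(\varepsilon)}B$, where the constant in the exponent depends only on $F$. The absolute values $|\cdot|_v$ satisfy the product formula, $\psi$ is the standard additive character, $G=\mathrm{GL}_2$, and $\hat y=\operatorname{diag}(y,1)$.

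Fix a nonempty finite set $S_0$ of finite places containing those above $2$ and those where $F$ or $\pi$ ramifies. Let $\Sigma$ consist of $S_0$, the archimedean places and the divisors of $\mathfrak q$. Put $|x|_\Sigma=\prod_{v\in\Sigma}|x|_v$. Note that $O(1)^{\#\Sigma}\preccurlyeq1$. For an idele $z$ let
$$\mathrm{Box}(z)=\{\xi\in F^\times:|\xi|_v\le|z|_v\text{ for all }v\}.$$

**Lemma 4.** *(a) We have $\#\mathrm{Box}(z)\ll|z|$.*

*If $|z|,|z'|\le C^{O(1)}$, then also:*

*(b) $\sum_{\xi\in\mathrm{Box}(z)}|z/\xi|_\Sigma\preccurlyeq|z|$;*

*(c) each $n\in F^\times$ has $\preccurlyeq1$ factorizations $n=\xi\xi'$ with $\xi\in\mathrm{Box}(z)$ and $\xi'\in\mathrm{Box}(z')$.*

*Proof.* Part (a) is the standard adelic lattice point bound. The box is empty if $|z|<1$.

For (b), fix $|z/\xi|_v$ at each $v\in\Sigma$, dyadically if $v\mid\infty$. By Rankin's trick there are $\preccurlyeq1$ nonempty classes. By (a), each contributes $O(|z|)$.

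In (c) we have $|n/z'|_v\le|\xi|_v\le|z|_v$, and the product over $v$ of the ratios of these bounds is $|zz'|$. The divisor bound leaves $\preccurlyeq1$ ideals $(\xi)$, and each has $O((\log C)^D)$ suitable generators. ∎

## 3. Reduction to a period

We realize $1\boxplus1$ by the derivatives of Eisenstein series at the central point. For $v\mid\infty$ fix a smooth $w_v\ge0$ of integral $1$, supported in $|y-1|\le1/2$, with $w_v(1)>0$. Fix a smooth vector $\varphi\in\pi$ with Whittaker function $\prod W_v$, where:

* $W_v(\hat y)=w_v(y)$ for $v\mid\infty$;
* for $v\in S_0$, $W_v(\hat y)$ is the indicator function of the generators of the inverse different;
* $W_v$ is normalized spherical elsewhere.

This is possible because the Kirillov model contains $C_c^\infty(F_v^\times)$. The vector $\varphi$ is independent of $\chi$. It and its derivatives are $\ll \mathrm{ht}^{1/2}\log(2+\mathrm{ht})$, where $\mathrm{ht}$ is the height on $G(F)\backslash G(\mathbb A)$. Its constant term vanishes on upper triangular matrices, since for $v\in S_0$ the vector $W_v$ maps to zero in the Jacquet module.

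Put $e_v=0$ for finite $v\notin S_0$. For $v\in S_0$ fix $e_v\ge1$ so large that $\varphi$ is invariant under
$$J_v(n)=\{x\in G(\mathcal O_v):x_{21}\in\mathfrak p_v^n,\ x_{22}\in1+\mathfrak p_v^{e_v}\}\qquad(n\ge e_v).$$

We choose an idele $T$, equal to $1$ outside $\Sigma$, such that for $v\in\Sigma$ the integrals
$$Z_v(s)=\int W_v(\hat y)\psi_v(T_vy)\chi_v(y)|y|_v^s\,d^\times y$$
satisfy
$$|T_v|_v\asymp C_v,\qquad|Z_v(0)|\gg C_v^{-1/2},\qquad Z_v(s)\ll(1+|s|)^{O(1)}C_v^{-1/2}\quad(|\operatorname{Re}s|\le1).\tag{1}$$

* For finite $v$ take $T_v=\varpi_v^{-f_v}$. Then $Z_v$ is a Gauss sum.
* For $v\mid\infty$ and large $\tau_v$, define $T_v$ by $\psi_v(T_vy)=\exp(-i\operatorname{Re}\tau_vy)$. Apply stationary phase at the unique, nondegenerate critical point $y=1$.
* For bounded $\tau_v$, note that $Z_v(0)$ is a nonzero real-analytic function of $T_v$. By compactness, (1) holds for a suitable $T_v$ with $1\le|T_v|\le2$.

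Let $\mu=\prod_{v\in\Sigma}\mu_v$, where $\mu_v$ is the Haar probability measure on $\mathcal O_v^\times$ for finite $v$, and $d\mu_v=w_v(u)\,du$ for $v\mid\infty$. For $t\in\mathbb A^\times$ put
$$\beta(u)=\begin{pmatrix}u/T&u\\0&1\end{pmatrix},\qquad I(t)=\int\varphi(\hat t\beta(u))\chi(u)\,d\mu(u).$$

**Lemma 5.** *We have $L(1/2,\pi\times\chi)\preccurlyeq C^{1/3}+C^{1/2}\sup|I(t)|$, where the supremum is over $C^{-1/3}\le|t|\le2C^{1/3}$.*

*Proof.* For $\operatorname{Re}s>1/2$, unfolding gives, up to a fixed constant,
$$\mathcal Z(s):=\int_{F^\times\backslash\mathbb A^\times}I(t)\chi(t)|t|^sd^\times t=\chi(T)|T|^sL^\Sigma(\tfrac12+s,\pi\times\chi)\prod_{v\in\Sigma}Z_v(s)\int|u|^{-s}d\mu(u).$$
By (1), $L(1/2,\pi\times\chi)\preccurlyeq C^{1/2}|\mathcal Z(0)|$. By (1) and the functional equation, $\mathcal Z(s)\preccurlyeq(1+|s|)^{O(1)}$ on both lines $\operatorname{Re}s=\pm(1/2+\varepsilon)$.

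Let $V$ be smooth, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\tilde V$. With $Y=C^{1/3}$,
$$\int I(t)\chi(t)\big(V(|t|/Y)-V(|t|Y)\big)d^\times t=\frac1{2\pi i}\int_{(1/2+\varepsilon)}\tilde V(-s)(Y^{-s}-Y^s)\mathcal Z(s)\,ds.$$
Shift the term with $Y^s$ to $\operatorname{Re}s=-1/2-\varepsilon$. The pole at $0$ gives $\mathcal Z(0)$, and both line integrals are $\preccurlyeq Y^{-1/2}$. A further pole occurs only if $\pi=1\boxplus1$ and $\chi=|\cdot|^{iy}$. It lies at height $|y|\asymp C^{1/D}$, where $\tilde V$ is negligible. ∎

From now on we fix $t$ in this range and an admissible $r$.

## 4. Amplification

**Test functions.** For $v\notin\Sigma$ let $h_v=1_{G(\mathcal O_v)}$. For finite $v\in\Sigma$ let $h_v=\operatorname{vol}(J_v)^{-1}1_{J_v}$, where $J_v=J_v(n_v)$ and $q_v^{n_v}=\max(q_v^{e_v},C_v/r_v)$. Thus $\operatorname{vol}(J_v)^{-1}\asymp C_v/r_v$.

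For $v\mid\infty$ let $R=(C_v/r_v)^{1/[F_v:\mathbb R]}$ and $\eta=C^{-\varepsilon}$. Fix a real $\Omega\in C_c^\infty(F_v^4)$ of integral $1$ whose moments of orders $1,\dots,A_0$ vanish, with $A_0$ large in terms of $\varepsilon$. Let $h_v(x)\,dx$ be the image of $\Omega(y)\,dy$ under
$$y\mapsto1+\eta\begin{pmatrix}y_1&y_2\\y_3/R&y_4\end{pmatrix}.$$
Put $h=\prod h_v$. By Taylor's theorem, $\int\varphi(gx)h(x)\,dx=\varphi(g)+O(C^{-10})$ at the points $g=\hat t\beta(u)$, since these have height $\le C^{O(1)}$.

Let $k_v(x)=\int h_v(xg)h_v(g)\,dg$. At finite places $k_v=h_v$. At $v\mid\infty$, matrix multiplication shows that
$$k_v(x)=\frac{C_v}{r_v}\,k_v^\flat(x_{11},x_{12},Rx_{21},x_{22}),\tag{2}$$
where $k_v^\flat$ is supported within $O(\eta)$ of $(1,0,0,1)$ and its derivatives of orders $0,\dots,10$ are $\preccurlyeq1$.

**The amplifier.** Let $C^\varepsilon\le L\le C^{1/3}$, and let $\lambda(\mathfrak l)$ be the normalized Hecke eigenvalues of $\pi$. Over primes with $L<\mathrm N\mathfrak l\le2L$ we have
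$$\sum|\lambda(\mathfrak l)|^2\gg L/\log L,\qquad\sum|\lambda(\mathfrak l)|^4\ll L^{1+\varepsilon}.$$
These follow from the Rankin–Selberg prime number theorem and the Gelbart–Jacquet lift; for $1\boxplus1$ we simply have $\lambda(\mathfrak l)=2$.

By Hölder's inequality and the pigeonhole principle, there is a set $\mathcal L$ of such primes, outside $\Sigma$ and all in one ideal class, with
$$\Lambda:=\sum_{\mathfrak l\in\mathcal L}|\lambda(\mathfrak l)|\gg L^{1-\varepsilon}.$$
Choose $|c_{\mathfrak l}|=1$ with $c_{\mathfrak l}\lambda(\mathfrak l)=|\lambda(\mathfrak l)|$. Let $h^{\mathfrak l}$ be $h$ with its factor at $\mathfrak l$ replaced by $\mathrm N\mathfrak l^{-1/2}1_{G(\mathcal O_{\mathfrak l})\hat\varpi G(\mathcal O_{\mathfrak l})}$, and put
$$\Phi(g)=\sum_{\mathfrak l\in\mathcal L}c_{\mathfrak l}\int h^{\mathfrak l}\big(\beta(u)^{-1}\hat t^{-1}g\big)\chi(u)\,d\mu(u).$$
Then
$$\Lambda\big(I(t)+O(C^{-10})\big)=\int_{G(F)\backslash G(\mathbb A)}\varphi(g)\sum_{\gamma\in G(F)}\Phi(\gamma g)\,dg.$$
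On the support of the sum, $|\det g|$ varies by a bounded factor and $\mathrm{ht}(g)\le C^{O(1)}$. So the integral of $|\varphi|^2$ over this support is $\preccurlyeq1$. We apply Cauchy–Schwarz and unfold.

To state the result, write $\gamma^t=\hat t^{-1}\gamma\hat t$ and
$$K_v(\gamma)=\iint\chi_v(u'/u)\,k_v\big(\beta(u')^{-1}\gamma\beta(u)\big)\,d\mu_v(u)\,d\mu_v(u'),\qquad K=\prod_{v\in\Sigma}K_v.$$
Let $\mathcal M(\mathfrak l,\mathfrak l')$ be the set of $\gamma\in G(F)$ such that $(\det\gamma)=\mathfrak l\mathfrak l'^{-1}$ and $\gamma^t$ has entries in $\mathfrak l'^{-1}\mathcal O_v$ for all $v\notin\Sigma$. Put
$$E(\mathfrak l,\mathfrak l')=\sum_{\gamma\in\mathcal M(\mathfrak l,\mathfrak l')}K(\gamma^t).$$
By the Hecke relations, the places outside $\Sigma$ give $\gamma$ the weight $\mathrm N(\mathfrak l\mathfrak l')^{-1/2}1_{\mathcal M(\mathfrak l,\mathfrak l')}+\delta_{\mathfrak l=\mathfrak l'}1_{\mathcal M(\mathcal O,\mathcal O)}$. Hence
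$$L^2|I(t)|^2\preccurlyeq L|E(\mathcal O,\mathcal O)|+\Big|\sum_{\mathfrak l,\mathfrak l'\in\mathcal L}\frac{c_{\mathfrak l}\bar c_{\mathfrak l'}}{\mathrm N(\mathfrak l\mathfrak l')^{1/2}}E(\mathfrak l,\mathfrak l')\Big|+C^{-10}.\tag{3}$$

## 5. Local estimates

**Lemma 6.** *Let $v\in\Sigma$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G(F_v)$, with $K_v(\gamma)\ne0$. Then $|\det\gamma|_v\asymp1$, and all entries have $|\cdot|_v\ll r_v$. For finite $v$ these statements hold with $=$ and $\le$. Moreover:*

1. *$r_vK_v(\gamma)\ll1$;*
2. *$r_vK_v(\gamma)\ll(C_v|b+c|_v)^{-1}$ if exactly one of $b,c$ vanishes;*
3. *$r_vK_v(\gamma)\ll\theta_v\,(r_v/C_v)^{1/2}|bc|_v^{-1/2}$ if $bc\ne0$.*

*Here $\theta_v=q_v^{1/2}$ if $v$ is finite and $a,d\in\mathfrak p_v$, and $\theta_v=1$ otherwise. For $v\mid\infty$, read $\preccurlyeq$ for $\ll$ in assertions 1–3.*

*Proof.* We drop the index $v$ where convenient, and put $\Delta=\det\gamma$. We have
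$$X:=\beta(u')^{-1}\gamma\beta(u)=\begin{pmatrix}(a-cu')u/u'&T\big((au+b)/u'-(cu+d)\big)\\cu/T&cu+d\end{pmatrix}.\tag{4}$$
The support conditions on $\det X$ and $X_{21}$ give the claims for $\Delta$ and $c$. Those on $X_{22},X_{11},X_{12}$ bound $d,a,b$ by $M:=\max(1,|c|)$, up to a constant if $v\mid\infty$. Put
$$\rho(u)=\frac{au+b}{u(cu+d)},\qquad P(u)=acu^2+2bcu+bd,\qquad\text{so that}\qquad\frac{\rho'}{\rho}=\frac{-P(u)}{u(au+b)(cu+d)}.$$
The discriminant of $P$ is $-4bc\Delta$. So if $bc\neq0$,
$$|P(u)|\gg|bc|^{1/2}\operatorname{dist}(u,\text{roots of }P\text{ in }\overline{F}_v).\tag{5}$$

**Archimedean places.** Here $|\cdot|$ is the usual absolute value. Replace the variable $u'$ by $x=X_{12}\ll\eta$, so that $u'=(au+b)/(cu+d+x/T)$. Then
$$\chi(u'/u)=\chi(\rho(u))\,\bar\chi\Big(1+\frac{x}{T(cu+d)}\Big).$$
Since $|\tau|\ll|T|$ and $|Rc/T|\ll1$, formula (2) gives
$$r_vK_v(\gamma)=\int_{x\ll1}\int\chi(\rho(u))A_x(u)\,du\,dx,$$
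where the derivatives of $A_x$ of order $j\le3$ are $\preccurlyeq M^j$. The support of $A_x$ lies in a ball of radius $O(1/M)$, and on it $|u|,|au+b|,|cu+d|\asymp1$. This proves assertion 1.

If $bc=0$, all entries are $O(1)$, and the phase $\operatorname{Re}(\tau\log\rho)$ has gradient $\asymp|\tau||b+c|$. Integration by parts proves assertion 2.

Let $bc\ne0$ and $\delta=(1+|\tau|)^{-1/2}|bc|^{-1/4}$. We claim that the $u$-integral is $\preccurlyeq\delta^{[F_v:\mathbb R]}$. This is trivial if $\delta\gg1/M$. That case includes $|\tau|\le1$, since $bc\ll M^2$.

Otherwise take a smooth partition of unity into balls of radius $\delta$. Bound trivially the $O(1)$ balls within $10\delta$ of a root of $P$. Rescale any other ball, at distance $j\delta$ from the roots, to unit size. By (5), the phase then has gradient of size $|\tau P|\delta\gg j$, and its higher derivatives are bounded by a constant times the gradient. Three integrations by parts gain $j^{-3}$, which is summable over the balls.

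This proves the claim. Thus $r_vK_v\preccurlyeq C_v^{-1/2}|bc|_v^{-1/4}$, and assertion 3 follows from $|bc|_v\ll r_v^2$.

**Finite places.** If $f=0$, everything follows from $K_v\ll1$. Let $f\ge1$ and $M=q^i$. If $M>1$, then (4) forces all four entries to have absolute value $M$. If $i=f$, then $r_v=C_v$, and $u,u'$ are each confined to one class modulo $\mathfrak p^f$. Hence $r_vK_v\ll q^{-f}$, as required.

Now let $\lambda=f-i\ge1$. Then $X_{22}$ must be a unit, and the condition on $X_{12}$ says that $u'\equiv u\rho(u)\pmod{\mathfrak p^f}$. Therefore
$$K_v(\gamma)=\frac{q^{-f}\,\mathcal I}{\operatorname{vol}(J_v)(1-1/q)^2},\qquad\mathcal I=\int_{\mathcal D}\chi(\rho(u))\,du,\tag{6}$$
where $\operatorname{vol}\mathcal O_v=1$ and
$$\mathcal D=\{u:\ u,\ au+b,\ cu+d\in\mathcal O_v^\times,\ \ cu+d\in1+\mathfrak p^e\}.$$
Thus $r_vK_v\ll|\mathcal I|\le1$, which is assertion 1.

In assertion 2, $a$ and $d$ are units. After inverting $u$ if $c=0$, we have $|\mathcal I|=|\int\chi(1+su)\,du|$ with $|s|=|b+c|$, where $\chi$ is extended by $0$ on $\mathfrak p$. The domain is $\mathcal O_v\setminus\mathfrak p$ if $e=0$, and a union of $O(1)$ cosets of $\mathfrak p^e$ otherwise. By primitivity, the integral over a coset of $\mathfrak p^j$ vanishes unless $|s|\le q^{j-f}$. So it is at most $(q^f|s|)^{-1}$, which proves assertion 2.

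For assertion 3, since $M\le r_v$, it suffices to show
$$\mathcal I\ll\theta_v\,q^{-\lambda/2}|bc|^{-1/2}.\tag{7}$$
For $u\in\mathcal D$ and $|z|<1/M$, the identity $\gamma(u+z)=\gamma u+z\Delta/((cu+d)(cu+d+cz))$ gives
$$\frac{\rho(u+z)}{\rho(u)}=1+\sum_{j\ge1}\rho_j(u)z^j,\qquad|\rho_j(u)|\le M^{j-1},\qquad|\rho_1(u)|=|P(u)|.\tag{8}$$
Let $k\ge\max(\lambda/2,e)$ be an integer. Then $\mathcal D$ is a union of cosets of $\mathfrak p^{i+k}$. On each, $\chi(\rho(u+z))=\chi(\rho(u))\chi(1+\rho_1(u)z)$. So only cosets on which $|P|\le q^{k-\lambda}$ contribute. By (5),
$$\operatorname{vol}\{u:|P(u)|\le y\}\ll y|bc|^{-1/2}.\tag{9}$$
Taking $k=\lceil\lambda/2\rceil+e$ proves (7) if $\lambda$ is even or $v\in S_0$. Three cases remain, all with $e=0$ and $q$ odd.

*Case $\lambda=2k+1\ge3$.* By the above, a coset of $\mathfrak p^{i+k}$ contributes only if $|P|\le q^{-k}$ somewhere on it. This then holds on the whole coset, since (8) gives $|\rho_1(u+z)-\rho_1(u)|\le M|z|$.

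For $u$ in such a coset, (8) gives $\chi(\rho(u+\varpi^{i+k}z))=\chi(\rho(u))\psi_0(Az^2+Bz)$. Here $\psi_0$ is a nontrivial additive character of the residue field, and $B=0$ exactly when $|P(u)|\le q^{-k-1}$. So either the mean of $\chi\circ\rho$ on the coset has modulus $\le q^{-1/2}$, or $\chi\circ\rho$ is constant there. In the latter case $|P|\le q^{-k-1}$ throughout the coset. By (9), both kinds of cosets contribute $O(q^{-k-1/2}|bc|^{-1/2})$.

*Case $\lambda=1$, $i=0$.* If $bc\in\mathfrak p$ or $a,d\in\mathfrak p$, then (7) is trivial. Otherwise $\rho$ has a simple zero or pole modulo $\mathfrak p$, and Weil's bound applies.

*Case $\lambda=1$, $i\ge1$.* The variable $w=cu+d$ runs over $\mathcal O_v^\times$, and
$$\chi(\rho(u))=\chi(-a/d)\,\chi\big(1+w/d-\Delta/(aw)\big).$$
This gives a Kloosterman sum modulo $\mathfrak p$. Hence $\mathcal I\ll q^{-1/2}M^{-1}$, which is (7). ∎

## 6. Proof of Theorem 2

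Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ contribute to $E(\mathfrak l,\mathfrak l')$. The matrix $\gamma^t$ has entries $a,\ b/t,\ ct,\ d$. By Lemma 6 there are $O(1)$ possible determinants. Also there is an idele $z$, with $|z|_\Sigma\asymp r$ and $|z|\asymp rL$, such that
$$a,d\in\mathrm{Box}(z),\qquad b\in\mathrm{Box}(zt),\qquad c\in\mathrm{Box}(z/t)$$
whenever these entries are nonzero. We sum $|K(\gamma^t)|$ using Lemmas 4 and 6.

* If $b=c=0$ or $a=d=0$, there are $\preccurlyeq1$ matrices. They contribute $\preccurlyeq1/r$.
* If exactly one of $b,c$ vanishes, there are $\preccurlyeq1$ pairs $(a,d)$. By Lemma 4(b) the contribution is $\preccurlyeq r^{-2}C^{-1}\cdot rL(|t|+|t|^{-1})\ll1/r$.
* If exactly one of $a,d$ vanishes, there are $\preccurlyeq1$ pairs $(b,c)$. Here $|bc|_\Sigma\asymp1$ and $\prod\theta_v\ll r/|a+d|_\Sigma$. The contribution is $\preccurlyeq(rC)^{-1/2}rL$.
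* If $abcd\ne0$, then $\prod\theta_v\ll(r^2/|ad|_\Sigma)^{1/2}$, so
$$K(\gamma^t)\preccurlyeq r^{-3/2}C^{-1/2}\Big(\frac{r^2}{|ad|_\Sigma}+\frac{r^2}{|bc|_\Sigma}\Big).$$
Either of $ad,bc\in\mathrm{Box}(z^2)$ determines $\gamma$ up to $\preccurlyeq1$ choices. The contribution is $\preccurlyeq(r/C)^{1/2}L^2$.

Thus
$$\sum_{abcd=0}|K(\gamma^t)|\preccurlyeq\frac1r+\Big(\frac rC\Big)^{1/2}L,\qquad\sum_{abcd\ne0}|K(\gamma^t)|\preccurlyeq\Big(\frac rC\Big)^{1/2}L^2.\tag{10}$$
The same bounds hold for $E(\mathcal O,\mathcal O)$ with $1$ in place of $L$. By (3),
$$C|I(t)|^2\preccurlyeq\frac C{rL}+(Cr)^{1/2}L.$$
Take $L=\max(C^\varepsilon,(C/r^3)^{1/4})$ and apply Lemma 5. The term $C^{1/3}$ is absorbed, because $\max(C^{3/8}r^{-1/8},(Cr)^{1/4})\ge C^{1/3}$. ∎

## 7. A trilinear estimate

In §§7–8, $\mathfrak m$ is any ideal of large norm $Q$ whose prime factors all have norm $>Q^{1/3}$. Thus $\mathfrak m$ is $\mathfrak p$, $\mathfrak p\mathfrak p'$ or $\mathfrak p^2$, and the residue characteristics are large. Let $\chi_1$ be a primitive character of $(\mathcal O/\mathfrak m)^\times$, extended by zero. Put
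$$H(x,y)=Q^{-1/2}\sum_{w\bmod\mathfrak m}\chi_1(w+y/x)\,\bar\chi_1(w)\,\bar\chi_1(w+1)$$
if $xy(x-y)$ is invertible modulo $\mathfrak m$, and $H(x,y)=0$ otherwise.

The function $H$ factors over the prime powers in $\mathfrak m$, is $O(1)$ by (7), and satisfies $H(ax,ay)=H(x,y)$ for invertible $a$. Let $\mathcal O(N)$ be the set of elements of $\mathcal O$ whose conjugates all have modulus $\le N^{1/D}$.

**Proposition 7.** *Let $Q^{1/3}\le N\le Q^{3/5}$, and let $\alpha_1,\alpha_2,\alpha_3:\mathcal O\to\mathbb C$ be bounded by $1$. Then*
$$\mathcal T:=\sum_{m,n\in\mathcal O(N)}\alpha_1(m)\alpha_2(n)\alpha_3(m-n)H(m,n)\ll_FN^2\Big(\frac{Q^{5/4}}{N^3}\Big)^{1/32}.$$

For $j,k$ invertible modulo $\mathfrak m$ and $z=(x,y)$, write $z+b=(x+b,y+b)$ and
$$\mathcal G(z)=H(x,y)\,\overline{H(x,y+k)}\,\overline{H(x+j,y)}\,H(x+j,y+k).$$
For $\mathbf b=(b_1,\dots,b_8)$ put
$$\mathfrak S(\mathbf b)=\sum_{z\in(\mathcal O/\mathfrak m)^2}\ \prod_{\nu=1}^4\mathcal G(z+b_\nu)\overline{\mathcal G(z+b_{\nu+4})}.$$
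This is a product of local sums $\mathfrak S_{\mathfrak p}$. We prove the following in §8.

**Lemma 8.** *Let $\mathfrak p^f\,\|\,\mathfrak m$ and $q=\mathrm N\mathfrak p$. There are closed subvarieties $X_1,X_2$ of affine $8$-space over $\mathcal O/\mathfrak p$, of degree $O(1)$, with $\dim X_1\le6$ and $\dim X_2\le4$, such that*
$$\mathfrak S_{\mathfrak p}(\mathbf b)\ll q^f\ \text{ if }\mathbf b\bmod\mathfrak p\notin X_1,\qquad\mathfrak S_{\mathfrak p}(\mathbf b)\ll q^{3f/2}\ \text{ if }\mathbf b\bmod\mathfrak p\notin X_2.$$
*All constants are absolute.*

*Proof of Proposition 7.* Let $B=Q^{1/4}$, $A=N/B$ and $\mathcal B=\mathcal O(B)$. Nonzero differences of elements of $\mathcal B$ have norm $O(B)$, so they are invertible modulo $\mathfrak m$. A variety of dimension $\delta$ and bounded degree has $O(B^\delta)$ points in $\mathcal B^8$. Lemma 8 and the trivial bound $\mathfrak S\ll Q^2$ therefore give
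$$\sum_{\mathbf b\in\mathcal B^8}|\mathfrak S(\mathbf b)|\ll QB^8+Q^{3/2}B^6+Q^2B^4\ll QB^8.\tag{11}$$

*Step 1: the shift.* Let $\mathcal A$ be the set of $a\in\mathcal O(A)$ coprime to $\mathfrak m$, so $\#\mathcal A\asymp A$. Set $\alpha_1=\alpha_2=0$ outside $\mathcal O(N)$. Replace $(m,n)$ by $(m+ab,n+ab')$, and average over $a\in\mathcal A$ and $b,b'\in\mathcal B$. By homogeneity,
$$H(m+ab,n+ab')=H(m/a+b,\ n/a+b').$$
For fixed $a,m,n$, the three weights are functions of $b$, $b'$ and $b-b'$ respectively. Define
$$\Psi(x,y)=\sup_{\alpha_i'}\ (\#\mathcal B)^{-2}\Big|\sum_{b,b'\in\mathcal B}\alpha_1'(b)\alpha_2'(b')\alpha_3'(b-b')H(x+b,y+b')\Big|,$$
where the supremum is over all functions bounded by $1$. Let $\omega(x,y)$ count the triples $(a,m,n)\in\mathcal A\times\mathcal O(2^DN)^2$ with $(m/a,n/a)\equiv(x,y)\pmod{\mathfrak m}$. Write $\mathbb E_\omega$ for the average with weight $\omega$. Then
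$$\mathcal T\ll N^2\,\mathbb E_\omega\Psi\le N^2(\mathbb E_\omega\Psi^4)^{1/4}.\tag{12}$$

*Step 2: multiplicities.* Clearly $\|\omega\|_1\asymp AN^2$. The quantity $\|\omega\|_2^2$ counts solutions of $ma'\equiv m'a$ and $na'\equiv n'a$. These congruences are equalities, since $AN\le Q^{19/20}$.

Put $\xi=a'/a$ and $\mathrm{Ht}(\xi)=\prod_v\max(1,|\xi|_v)\ll A$. By Lemma 4(a), each $\xi$ allows $O(A/\mathrm{Ht}(\xi))$ values of $a$, and $O(N/\mathrm{Ht}(\xi))$ values of each of $m,n$. There are $O(Y^2)$ elements $\xi$ with $\mathrm{Ht}(\xi)\le Y$ [Sc]. Hence
$$\|\omega\|_2^2\ll AN^2\sum_\xi\mathrm{Ht}(\xi)^{-3}\ll AN^2.$$
By Hölder's inequality, every function $S$ on $(\mathcal O/\mathfrak m)^2$ satisfies
$$\mathbb E_\omega|S|\le\|\omega\|_1^{-1/4}\|\omega\|_2^{1/4}\|S\|_8\ll(AN^2)^{-1/8}\|S\|_8.\tag{13}$$

*Step 3: removing the weights.* Two applications of Cauchy–Schwarz remove $\alpha_1'$ and $\alpha_2'$. They leave a sum over rectangles $\{b_1,b_2\}\times\{b_1',b_2'\}$. Write
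$$(b_1,b_2,b_1',b_2')=(b,\ b+j,\ b+i,\ b+i+k).$$
The four factors $\alpha_3'$ depend on $i,j,k$ but not on $b$. Therefore
$$\Psi(x,y)^4\ll\frac1B+\frac1{B^4}\sum_{\substack{i,j,k\in\mathcal B-\mathcal B\\jk\ne0}}|S_{ijk}(x,y)|,\qquad S_{ijk}(x,y)=\sum_{b\in\mathcal B_{ijk}}\mathcal G\big((x,y+i)+b\big),$$
where $\mathcal B_{ijk}\subset\mathcal B$ does not depend on $x,y$.

By (11), $\|S_{ijk}\|_8^8\ll QB^8$. So (13) gives
$$\mathbb E_\omega\Psi^4\ll\frac1B+\Big(\frac Q{AN^2}\Big)^{1/8}\ll\Big(\frac{Q^{5/4}}{N^3}\Big)^{1/8}.$$
Insert this in (12). ∎

## 8. Proof of Lemma 8

For $z=(x,y)$ put $x_1=x$, $x_2=x+j$, $y_1=y$ and $y_2=y+k$. If these four elements are not distinct modulo $\mathfrak p$, then $\mathcal G(z+b)=0$ for all $b$. We therefore consider only those $z$ for which they are distinct. Let $\mathbb F=\mathcal O/\mathfrak p$. Over an extension $\mathbb F'$ of $\mathbb F$, multiplicative characters are composed with the norm.

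### 8.1. Moments imply stratification

The following is a form of Xu's principle [Xu], [FKMS, §2].

**Lemma 9.** *For $\mathbf b\in\mathbb F'^8$ let $S(\mathbf b,\mathbb F')=|\mathbb F'|^{-h}\sum_w\chi_1(g(\mathbf b,w))$. Here $h$ is an integer, $g$ is a rational function over $\mathbb F$, and $(\mathbf b,w)$ avoids a hypersurface containing the zeros and poles of $g$. Suppose that the number of variables and all degrees are $O(1)$, and that*
$$\sum_{\mathbf b\in\mathbb F'^8}|S(\mathbf b,\mathbb F')|^4\ll|\mathbb F'|^{12}$$
*for all finite $\mathbb F'/\mathbb F$. Then for each integer $n$ we have $S(\mathbf b,\mathbb F)\ll|\mathbb F|^{n/2}$ outside a closed subvariety of degree $O(1)$ and dimension $\le10-2n$.*

*Proof.* The sum is the trace function of a Tate twist of the compactly supported direct image of a Kummer sheaf. This complex has bounded complexity in the sense of [SFFK]. By [SFFK, §6], affine space is a disjoint union of $O(1)$ smooth connected strata over $\mathbb F$, of bounded degree, on which its cohomology sheaves are lisse of bounded rank.

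Let $Y$ be a stratum with an $\mathbb F$-point, so that $Y$ is geometrically connected. On $Y$ we can write $S=\sum n_i\operatorname{tr}\mathcal F_i$ with integers $n_i\ne0$ and distinct arithmetically irreducible lisse sheaves $\mathcal F_i$. By [De], each $\mathcal F_i$ is pure of integral weight. Discard $Y$ if the sum is empty, and otherwise let $w_Y$ be the largest weight. Then $S\ll|\mathbb F|^{w_Y/2}$ on $Y(\mathbb F)$.

By Deligne's theorem and Schur's lemma, the quantity
$$|\mathbb F'|^{-\dim Y-w_Y}\sum_{Y(\mathbb F')}|S|^2$$
has Cesàro mean $\sum n_i^2\ge1$ as $[\mathbb F':\mathbb F]$ varies, where the last sum is over the $\mathcal F_i$ of weight $w_Y$. By Cauchy–Schwarz, $\sum_{Y(\mathbb F')}|S|^4\gg|\mathbb F'|^{\dim Y+2w_Y}$ for infinitely many $\mathbb F'$. Hence $\dim Y\le12-2w_Y$. Take the union of the closures of the strata with $w_Y\ge n+1$. ∎

### 8.2. The case $f=1$

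We work over any $\mathbb F'$, write $q$ for its size, and let $\psi_0$ be a nontrivial additive character. Evaluating two Gauss sums shows that, for $s\ne0,1$,
$$\sum_{u_1u_2=sv_1v_2\neq0}\psi_0(u_1+u_2-v_1-v_2)\bar\chi_1(v_1)\chi_1(v_2)=\chi_1(-1)\,q^{3/2}H(1,s).$$
The left side is Katz's hypergeometric sum with parameters $(1,1;\chi_1,\bar\chi_1)$. By [Ka, Theorem 8.4.2], $H(1,s)$ is, up to sign, the trace function of a lisse sheaf on $\mathbb P^1\setminus\{0,1,\infty\}$ with these properties:

* it has rank $2$ and is tame, geometrically irreducible and pure of weight $0$;
* its local monodromy at $0$ is a nontrivial unipotent, and at $1$ it is a nontrivial pseudoreflection;
* at $\infty$ it has characters $\chi_1,\bar\chi_1$, with a Jordan block of size $2$ if they coincide.

An irreducible algebraic subgroup of $\mathrm{GL}_2$ containing a nontrivial unipotent contains $\mathrm{SL}_2$. Also, all three local monodromies are nonscalar. Hence $b\mapsto H(x_i+b,y_l+b)$ comes from a sheaf whose monodromy group contains $\mathrm{SL}_2$, and whose adjoint is ramified exactly at $\{-x_i,-y_l,\infty\}$. The same holds for its complex conjugate.

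Expanding the fourth power gives
$$\sum_{\mathbf b}|\mathfrak S_{\mathfrak p}(\mathbf b)|^4=\sum_{z_1,\dots,z_4}\Big|\sum_b\mathcal G(z_1+b)\mathcal G(z_2+b)\overline{\mathcal G(z_3+b)\mathcal G(z_4+b)}\Big|^8.\tag{14}$$
The inner summand comes from a tensor product of sixteen such sheaves $\mathcal F_\nu$. The geometric monodromy group of $\bigoplus\mathcal F_\nu$ is reductive. Exactly one simple ideal $\mathfrak s_\nu$ of its Lie algebra acts nontrivially on $\mathcal F_\nu$, and $\mathfrak s_\nu\cong\operatorname{Ad}\mathcal F_\nu$ as a representation of the group.

Suppose that the ramification set of one $\operatorname{Ad}\mathcal F_\nu$ differs from all the others. Then $\mathfrak s_\nu$ acts trivially on the other factors, so the tensor product has no coinvariants. By [De], the inner sum in (14) is then $O(q^{1/2})$.

Call $z$ and $z'$ *linked* if $\{x_i,y_l\}=\{x'_{i'},y'_{l'}\}$ for some indices. Each $z$ is linked to $O(1)$ points, and its own four pairs $\{x_i,y_l\}$ are distinct. So the inner sum is $O(q^{1/2})$ unless each of $z_1,\dots,z_4$ is linked to another of them. There are $O(q^4)$ such quadruples. Thus (14) is
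$$\ll q^8\cdot q^4+q^4\cdot q^8\ll q^{12}.$$
Lemma 9 with $n=2$ and $n=3$ gives $X_1$ and $X_2$.

### 8.3. The case $f=2$

Modulo $\mathfrak p$, the critical points of $(w+s)/(w(w+1))$ are given by $(w+s)^2=s(s-1)$. By stationary phase, $H(1,s)$ is the sum of $\chi_1\big((w+s)/(w(w+1))\big)$ over arbitrary lifts of these points.

Put $s=y/x$ and $\zeta=s/(w+s)$, so that $\zeta^2=y/(y-x)$ in $\mathbb F$. Replacing $(x,y)$ by $(x+\varpi x',y+\varpi y')$ multiplies the term indexed by $\zeta$ by
$$\chi_1\big(1+\varpi\zeta(y'/y-x'/x)\big).$$

For $z$ modulo $\mathfrak p$, define a smooth affine curve and a map from it to the plane:
$$\Gamma_z=\Big\{\big(b,(\zeta_{il})_{i,l\le2}\big):\ \zeta_{il}^2=\frac{y_l+b}{y_l-x_i},\ \ (x_i+b)(y_l+b)\ne0\Big\},$$
$$V_z=\Big(\sum_{i,l}\frac{\zeta_{il}}{x_i+b},\ \sum_{i,l}\frac{\zeta_{il}}{y_l+b}\Big).$$
Let $\mathcal V_{\mathbf b}$ be the variety of tuples $(z,P_1,\dots,P_8)$ with $P_\nu\in\Gamma_z$ above $b_\nu$ and $\sum_\nu V_z(P_\nu)=0$. Sum over $x',y'$, absorbing the signs from complex conjugation into the $\zeta_{il}$. This gives
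$$|\mathfrak S_{\mathfrak p}(\mathbf b)|\le|\mathbb F|^2\,\#\mathcal V_{\mathbf b}(\mathbb F).\tag{15}$$

We claim that over every $\mathbb F'$, of size $q$,
$$\sum_{\mathbf b}\#\mathcal V_{\mathbf b}(\mathbb F')^2\ll q^8.\tag{16}$$
Assume this for now. By Lang–Weil, the fibre square of the family $\mathcal V$ has dimension $\le8$. So the closure $X_\delta$ of $\{\mathbf b:\dim\mathcal V_{\mathbf b}\ge\delta\}$ has dimension $\le8-2\delta$. It has bounded degree by Chevalley's constructibility theorem, since $\mathcal V$ is a specialization of one scheme over $\mathbb Z[j,k]$. Outside $X_\delta$ we have $\#\mathcal V_{\mathbf b}(\mathbb F)\ll|\mathbb F|^{\delta-1}$, and (15) proves Lemma 8.

To prove (16) we detect the equations by additive characters. By Weil's bound on curves [Bo], the sum of $\psi_0\circ g$ over a curve of bounded degree is $O(q^{1/2})$, provided $g$ has bounded degree and is nonconstant on every geometric component. Here we use that the characteristic is large.

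On a geometric component of $\Gamma_z$ we have $\zeta_{il}=\kappa_{il}\sqrt{y_l+b}$, with constants satisfying $\kappa_{il}^2=1/(y_l-x_i)$. Note that $\kappa_{1l}+\kappa_{2l}\ne0$, since $x_1\ne x_2$. For $\xi=(\xi_1,\xi_2)$,
$$\xi\cdot V_z=\sum_{l=1}^2\sqrt{y_l+b}\,\Big(\frac{\xi_1\kappa_{1l}}{x_1+b}+\frac{\xi_1\kappa_{2l}}{x_2+b}+\frac{\xi_2(\kappa_{1l}+\kappa_{2l})}{y_l+b}\Big).\tag{17}$$
The functions $1$ and $\sqrt{y+b}$, for distinct $y$, are linearly independent over $\bar{\mathbb F}(b)$. So (17) is constant only if $\xi=0$, and
$$\sum_{\mathbf b}\#\mathcal V_{\mathbf b}(\mathbb F')=q^{-2}\sum_{z,\xi}\Big(\sum_{\Gamma_z(\mathbb F')}\psi_0(\xi\cdot V_z)\Big)^8\ll q^8.\tag{18}$$

Call $z$ and $z'$ *close* if $\{x_1,x_2\}$ meets $\{x_1',x_2'\}$ and $\{y_1,y_2\}$ meets $\{y_1',y_2'\}$. Each $z$ is close to $O(1)$ points. By (18), close pairs contribute $O(q^8)$ to (16). The other pairs contribute
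$$q^{-4}\sum_{z,z'\text{ not close}}\ \sum_{\xi,\xi'}\Big(\sum\psi_0(\xi\cdot V_z+\xi'\cdot V_{z'})\Big)^8,\tag{19}$$
where the inner sum is over the fibre product of $\Gamma_z$ and $\Gamma_{z'}$ over the $b$-line. We count the tuples $(z,z',\xi,\xi')$ for which the phase is constant on some component.

* If $\{y_1,y_2\}$ and $\{y_1',y_2'\}$ are disjoint, (17) forces $\xi=\xi'=0$. This gives $O(q^4)$ tuples.
* Otherwise $y_l=y'_{l'}$ for some $l,l'$, which holds for $O(q^3)$ pairs $(z,z')$. Since the pair is not close, $x_1,x_2,x_1',x_2',y_l$ are distinct. The coefficient of $\sqrt{y_l+b}$ must vanish. Its residues force $\xi_1=\xi_1'=0$, and determine $\xi_2$ from $\xi_2'$ up to $O(1)$ choices. This again gives $O(q^4)$ tuples.

Hence (19) is $\ll q^{-4}(q^4\cdot q^8+q^8\cdot q^4)\ll q^8$. This proves (16), and so Lemma 8. ∎

## 9. Proof of Theorem 3

If $C_0>C^{1/187}$, use Theorem 2 with $r=1$. Otherwise put
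$$r=1,\qquad Q=\mathrm N\mathfrak m=C/C_0,\qquad L=C^{59/232}C_0^{-187/232}\in[C^{1/4},C^{59/232}].$$
By (3) and (10),
$$L^2|I(t)|^2\preccurlyeq L+|\mathcal S|,\tag{20}$$
where $\mathcal S$ is the part of the double sum in (3) coming from matrices with no zero entry.

**Passing to integral matrices.** From a fixed set of integral ideal class representatives, choose $\mathfrak a$ such that $\mathfrak a\mathfrak l'=(\ell')$ is principal for all $\mathfrak l'\in\mathcal L$. Choose each $\ell'$ with all conjugates of modulus $\asymp L^{1/D}$. Since $C$ is large, $\mathfrak m$ is coprime to $\mathfrak a$ and to the primes in $S_0$.

Write $g=\ell'\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Let $z$ be an idele whose finite part generates $\mathfrak a$, and whose archimedean components are a large constant times $L^{1/D}$. Then
$$\mathcal S=\sum_{\substack{a,d\in\mathrm{Box}(z)\\b\in\mathrm{Box}(zt),\ c\in\mathrm{Box}(z/t)}}\ \sum_{\substack{\mathfrak l,\mathfrak l'\in\mathcal L\\(\det g)=\mathfrak a^2\mathfrak l\mathfrak l'}}\frac{c_{\mathfrak l}\bar c_{\mathfrak l'}}{\mathrm N(\mathfrak l\mathfrak l')^{1/2}}\,K(g^t/\ell').$$
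The inner sum has at most two terms. Put $m=ad$ and $n=bc$. These lie in $\mathcal O(N)$ for some $N\asymp L^2$, and $Q^{1/3}\le N\le Q^{3/5}$. By Lemma 4(c), each $m$ arises from $\preccurlyeq1$ pairs $(a,d)$, and each $n$ from $\preccurlyeq1$ pairs $(b,c)$.

**Terms with $mn$ not coprime to $\mathfrak m$.** Use assertion 1 of Lemma 6 at $v\nmid\mathfrak m$, and the better of assertions 1 and 3 at $v\mid\mathfrak m$. This gives
$$K(g^t/\ell')\preccurlyeq Q^{-1/2}\,\mathrm N\big(\gcd(m,\mathfrak m)\gcd(n,\mathfrak m)\big)^{1/2}.$$
An ideal $\mathfrak d$ has $O(N/\mathrm N\mathfrak d)$ nonzero elements in $\mathcal O(N)$. So these terms contribute
$$\preccurlyeq L^{-1}Q^{-1/2}N^2Q^{-1/6}.\tag{21}$$

**The places dividing $\mathfrak m$.** Now let $mn$ be coprime to $\mathfrak m$, and put $\chi_1=\prod_{v\mid\mathfrak m}\chi_v$. The function $\rho$ is unchanged when the matrix is scaled. For a matrix with unit entries $a,b,c,d$, substituting $u=(d/c)w$ in (6) gives
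$$\rho(u)=\frac ad\cdot\frac{w+bc/ad}{w(w+1)}.$$
Conjugation by $\hat t$ preserves $a$, $d$ and $bc$. Hence, for a constant $\kappa_{\mathfrak m}\asymp1$,
$$\prod_{v\mid\mathfrak m}K_v(g^t/\ell')=\kappa_{\mathfrak m}Q^{-1/2}\chi_1(a/d)\,H(m,n).\tag{22}$$

**The other places.** For $v\in\Sigma$ with $v\nmid\mathfrak m$, apply Fourier inversion on $M_2(F_v)$:
$$k_v(X/\ell')=\int\phi_{v,\ell'}(\Xi)\,\psi_v(\operatorname{tr}\Xi X)\,d\Xi.$$
We claim that
$$\prod_{v\in\Sigma,\ v\nmid\mathfrak m}\int\sup_{\ell'}|\phi_{v,\ell'}(\Xi)|\,d\Xi\preccurlyeq C_0.\tag{23}$$
Each integral is unchanged by an invertible linear substitution in $X$ that does not depend on $\ell'$.

For $v\mid\infty$, the number $\zeta=\ell'/L^{1/D}$ lies in a fixed compact subset of $F_v^\times$. The Fourier transform of $k_v^\flat(\cdot/\zeta)$ is therefore $\preccurlyeq(1+\|\Xi\|)^{-9}$, uniformly in $\ell'$. By (2), the integral is $\preccurlyeq C_v$.

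For finite $v$ we have $n_v\ge1$. So $J_v$ is a product of four sets, each equal to $\mathcal O_v^\times$ or to a coset of an ideal. The Fourier transform of $1_{J_v}$ thus has $L^1$-norm at most $4$, and its modulus is invariant under scaling by units. Since $|\ell'|_v$ does not depend on $\ell'$, the integral is $\ll\operatorname{vol}(J_v)^{-1}\ll C_v$. This proves (23).

**Conclusion.** Insert these expansions in the definition of $K_v$, and fix $u,u',\Xi$ at each $v\in\Sigma$ with $v\nmid\mathfrak m$. The matrix $\beta(u')^{-1}g^t\beta(u)$ is linear in $a,b,c,d$. So the additive character is a product of four functions of modulus one, one for each entry.

Sum over $ad=m$, including the factor $\chi_1(a/d)$ from (22). This gives a weight $\alpha_1(m)\preccurlyeq1$. Summing over $bc=n$ gives $\alpha_2(n)\preccurlyeq1$. The sum over $\mathfrak l,\mathfrak l'$, including the factors $\phi_{v,\ell'}(\Xi_v)$, gives a weight
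$$\alpha_3(m-n)\ll L^{-1}\prod_v\sup_{\ell'}|\phi_{v,\ell'}(\Xi_v)|.$$
Apply Proposition 7 and integrate using (23). The resulting bound dominates (21), so
$$\mathcal S\preccurlyeq L^{-1}C_0\,Q^{-1/2}L^4\Big(\frac{Q^{5/4}}{L^6}\Big)^{1/32}.$$
By (20) and the choice of $L$,
$$C|I(t)|^2\preccurlyeq\frac CL+C^{69/128}C_0^{187/128}L^{13/16}=2\,C^{173/232}C_0^{187/232}.$$
Since $\frac{173}{464}=\frac38-\frac1{464}$, Lemma 5 proves Theorem 3. This completes the proof of Theorem 1. ∎

## References

[BFW] O. Balkanova, D. Frolenkov, H. Wu, *On Weyl's subconvex bound for cube-free Hecke characters: totally real case*, arXiv:2108.12283.

[BH] V. Blomer, G. Harcos, *Hybrid bounds for twisted L-functions*, J. reine angew. Math. 621 (2008).

[BM] V. Blomer, D. Milićević, *p-adic analytic twists and strong subconvexity*, Ann. Sci. ÉNS 48 (2015).

[Bo] E. Bombieri, *On exponential sums in finite fields*, Amer. J. Math. 88 (1966).

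[By] V. A. Bykovskiĭ, *A trace formula for the scalar product of Hecke series and its applications*, Zap. Nauchn. Sem. POMI 226 (1996).

[CI] J. B. Conrey, H. Iwaniec, *The cubic moment of central values of automorphic L-functions*, Ann. of Math. 151 (2000).

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[DFI] W. Duke, J. Friedlander, H. Iwaniec, *Bounds for automorphic L-functions*, Invent. Math. 112 (1993).

[FI] J. Friedlander, H. Iwaniec, *Incomplete Kloosterman sums and a divisor problem*, Ann. of Math. 121 (1985).

[FKM] É. Fouvry, E. Kowalski, Ph. Michel, *Algebraic twists of modular forms and Hecke orbits*, GAFA 25 (2015).

[FKMS] É. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, *Bilinear forms with trace functions*, arXiv:2511.09459.

[GLiQ] Z. Gao, C. Li, Z. Qi, *Hybrid Weyl subconvexity over imaginary quadratic fields*, arXiv:2608.05934.

[GLuQ] Z. Gao, S. Luo, Z. Qi, *Hybrid Weyl-type bound for p-power twisted GL(2) L-functions*, arXiv:2303.03744.

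[Go] A. Good, *The square mean of Dirichlet series associated with cusp forms*, Mathematika 29 (1982).

[JN] S. Jana, P. Nelson, *Analytic newvectors for GL_n(R)*, arXiv:1911.01880.

[Ka] N. Katz, *Exponential sums and differential equations*, Ann. of Math. Studies 124 (1990).

[KMS] E. Kowalski, Ph. Michel, W. Sawin, *Bilinear forms with Kloosterman sums and applications*, Ann. of Math. 186 (2017).

[LM] Y. Lin, Ph. Michel, *On algebraic twists with composite moduli*, Ramanujan J. (2024).

[MV] Ph. Michel, A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).

[Ne] P. Nelson, *Eisenstein series and the cubic moment for PGL(2)*, arXiv:1911.06310.

[PY] I. Petrow, M. Young, *The Weyl bound for Dirichlet L-functions of cube-free conductor*, Ann. of Math. 192 (2020); *The fourth moment of Dirichlet L-functions along a coset and the Weyl bound*, Duke Math. J. 172 (2023).

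[Sc] S. Schanuel, *Heights in number fields*, Bull. Soc. Math. France 107 (1979).

[SFFK] W. Sawin, A. Forey, J. Fresán, E. Kowalski, *Quantitative sheaf theory*, J. Amer. Math. Soc. 36 (2023).

[So] P. Söhne, *An upper bound for Hecke zeta-functions with Groessencharacters*, J. Number Theory 66 (1997).

[Wu] H. Wu, *Burgess-like subconvex bounds for GL₂×GL₁*, GAFA 24 (2014).

[Xu] J. Xu, *Stratification for multiplicative character sums*, IMRN (2020), arXiv:1709.01663.

[Ya] L. Yang, *Relative trace formula and twisted L-functions: the Burgess bound*, arXiv:2305.10719.
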